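\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{The information content of points on curves and sharp dimension bounds for unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\Dim}{Dim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{abstract}
Consider a family of curves in $\R^n$, each determined by its derivatives of order less than $N$ at any one point. For every integer $0\le j<n-1$, we show that a typical point $z$ on a curve $\gamma$ of the family satisfies
\[
K_r(z)\geq r+\min_{\rho\le r}\big\{K_\rho(\gamma)-j(N-1)\rho+(j+1)(r-\rho)\big\}-o(r).
\]
It follows that for $0\le\beta\le1$, a set of such curves of Hausdorff dimension $Nj+\beta$ covers a set of dimension at least $1+j+\beta$. This is sharp, and it extends the known theorems for lines and for plane curves to every order and every dimension. It also gives a restricted projection theorem for every analytic curve of linear maps. For $k$-planes we find the optimal complexity bound at each precision, and we deduce the sharp lower bound on the packing dimension of a union of $k$-planes.
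\end{abstract}
\maketitle

\section{Introduction}

A circle can be recovered from three of its points and a line from two, so a typical point on a curve should hold a definite share of the information in the curve. Fiedler \cite{F} proved this for lines: a typical point on $\ell$ has complexity at least $r+K_r(\ell)/2-o(r)$ at precision $r$. Equality holds for a random line inside a fixed subspace. But subspaces have integer dimension, and one expects much more information when the complexity of the line falls between these special values. We prove that this is so, for curves of any order.

Write $n=d+1$ and let $N\geq2$. Let $W\subseteq\R^D$ be compact, and for $w\in W$ let $\gamma_w:[0,1]\to\R^d$ be a $C^N$ function. We call this a \emph{family of order $N$} if there is a constant $L$ such that for all $w,w'\in W$ and $x\in[0,1]$, with $\Delta=\gamma_w-\gamma_{w'}$,
\begin{equation}\label{eq:order}
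\|\gamma_w\|_{C^N}\le L,\qquad \|\Delta\|_{C^N}\le L|w-w'|,\qquad |w-w'|\le L\max_{i<N}|\Delta^{(i)}(x)|.
\end{equation}
By Gr\"onwall's inequality, the solutions of any Lipschitz system $\gamma^{(N)}=F(x,\gamma,\dots,\gamma^{(N-1)})$ with initial data in a compact set form such a family. We say that the family has \emph{ranks} $d_1,\dots,d_{N-1}$ if there are linear maps $T_i:\R^d\to\R^{d_i}$ such that always
\begin{equation}\label{eq:ranks}
|\Delta^{(i)}(x)|\le L\Big(|T_i\Delta^{(i)}(x)|+\max_{k<i}|\Delta^{(k)}(x)|\Big).
\end{equation}
Put
\[
m_j=\sum_{i=1}^{N-1}\min\{j,d_i\}.
\]
Every family has ranks $d,\dots,d$, and then $m_j=(N-1)j$. The reader may keep this case in mind. Our main algorithmic result is the following.

\begin{thm}\label{thm:curves}
Fix a family of order $N$ with ranks $d_1,\dots,d_{N-1}$, an integer $0\le j<d$, and $\ve>0$. There are $\eta>0$ and $r_0$ such that the following holds for every admissible oracle $A$, every $w\in W$ and $x\in[0,1]$, and every $r\geq r_0$. If $K^A_r(x\mid w)\geq(1-\eta)r$, then
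\[
K^A_r(\gamma_w(x)\mid x)\geq\min_{0\le\rho\le r}\big\{K^A_\rho(w)-m_j\rho+(j+1)(r-\rho)\big\}-\ve r.
\]
\end{thm}

\noindent An admissible oracle is one that contains a description of the family; precise definitions are in Section 2. For plane curves the theorem is an exact formula, since $\gamma_w(x)$ can be described by $w$ at precision $\rho$ and $r-\rho$ further bits. The point-to-set principle turns Theorem \ref{thm:curves} into a classical statement.

\begin{thm}\label{thm:unions}
Take a family as above, a nonempty set $X\subseteq W$, and an integer $0\le j<d$.
\begin{enumerate}
\item[(a)] If $E\subseteq\R^n$ meets the graph of $\gamma_w$ in a set of Hausdorff dimension $1$ for every $w\in X$, then
\[
\dim_H(E)\geq1+\min\{\dim_H(X)-m_j,\ j+1\}.
\]
\item[(b)] If $X$ is Borel, then for almost every $x\in[0,1]$,
\[
\dim_H\{\gamma_w(x):w\in X\}\geq\min\{\dim_H(X)-m_j,\ j+1\}.
\]
\end{enumerate}
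For any ranks $d\geq d_1\geq\dots\geq d_{N-1}$, there is a polynomial family in which the best of these bounds is attained for every value of $\dim_H(X)$.
\end{thm}

For example, circles are locally graphs, smoothly parametrized by their $2$-jets. So for $0\le\beta\le1$, a set of circles in $\R^n$ of dimension $3j+\beta$ covers a set of dimension at least $1+j+\beta$. Circles in parallel $(j+1)$-planes show that this is sharp when $j\geq1$. Geodesics of a smooth Riemannian metric obey the same bound with $2j+\beta$ in place of $3j+\beta$. Linear families give a restricted projection theorem.

\begin{cor}\label{cor:proj}
Let $\pi_x:\R^D\to\R^d$ be linear maps depending real-analytically on $x$ in an interval, with $\bigcap_x\ker\pi_x=\{0\}$. Let $d_i$ be the generic rank of $(\pi_x,\dots,\pi_x^{(i)})$ minus that of $(\pi_x,\dots,\pi_x^{(i-1)})$. Then for every Borel $X\subseteq\R^D$ and almost every $x$,
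\[
\dim_H(\pi_xX)\geq\max_{0\le j<d}\ \min\Big\{\dim_H(X)-\sum_{i\geq1}\min\{j,d_i\},\ j+1\Big\}.
\]
\end{cor}

Two edges of Theorem \ref{thm:unions} were known. The statement for lines was conjectured by Oberlin \cite{O} and proved by Zahl \cite{Z1}, and Gan \cite{G} proved its analogue for $k$-planes, following work of H\'era, Keleti and M\'ath\'e \cite{HKM} and H\'era \cite{H}. The case $d=1$ goes back to Wolff's theorem on circles \cite{W}. It was developed in \cite{KOV,PYZ} for order three, and by Zahl \cite{Z2} and Gan, Guo and Wang \cite{GGW} for smooth families of any order, using incidence geometry or decoupling. Several of these papers prove finer estimates, which we do not recover. To our knowledge the sharp bound was open when $d\geq2$, $N\geq3$ and $j\geq1$, even for circles in $\R^3$.

Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} recently proved Marstrand-type theorems for families of projections that avoid Schubert cycles at every scale. Smooth curves of projections do not do so when $D\geq3$, and those authors note how little is known about such curves when $1<d<D-1$. Corollary \ref{cor:proj} is the best bound that depends only on the ranks. A particular curve can do better, as the osculating planes in \cite{GGW} do, and we do not determine the optimal bound for each individual curve.

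For planes we can say exactly how much information is guaranteed. Let $n=k+d$ and let $V$ be the graph of $V(x)=a+x_1b_1+\dots+x_kb_k$. We identify $V$ with its coefficients $a,b_1,\dots,b_k$, which we take in $[0,1]^d$.

\begin{thm}\label{thm:planes}
For $\ve>0$ and $M\geq1$ there are $\eta>0$ and $r_0$ such that the following holds for every oracle $A$, plane $V$, point $x\in[0,1]^k$, and precisions $0=\rho_0\le\dots\le\rho_M=r$ with $r\geq r_0$. If $K_r^A(x\mid V)\geq(k-\eta)r$, then
\[
K^A_r(V(x)\mid x)\geq\inf_J\Big\{\int_0^rJ+\sum_{i=1}^M\Big(K^A_{\rho_i}(V)-K^A_{\rho_{i-1}}(V)-(k+1)\int_{\rho_{i-1}}^{\rho_i}J\Big)_+\Big\}-\ve r,
\]
where $J$ ranges over the nondecreasing functions $[0,r]\to\{0,1,\dots,d\}$.
\end{thm}

The case $k=M=1$ contains the main theorem of \cite{F}. As the partition is refined, the bound becomes optimal for every shape of the function $\rho\mapsto K^A_\rho(V)$; see the end of Section 5. Already $M=2$ settles the packing dimension of unions of planes, which was studied in \cite{F2}.

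\begin{thm}\label{thm:packing}
Let $\mathcal V$ be a nonempty set of $k$-planes in $\R^n$ with $\dim_P(\mathcal V)=(k+1)j+\beta$, where $0\le j<n-k$ and $0\le\beta\le k+1$. If $E$ meets each plane of $\mathcal V$ in a set of Hausdorff dimension $k$, then
\[
\dim_P(E)\geq k+j+\frac{(k+1)\beta}{k+1+k\beta}.
\]
This is sharp for all $n,k,j$ and $\beta$.
\end{thm}

\noindent For hyperplanes this is the bound familiar from the projection theorem of Falconer and Howroyd \cite{FH}; see also \cite{F2}.

\subsection{Overview of the proofs}

We record the complexity of all the derivatives $\gamma(x),\dots,\gamma^{(N-1)}(x)$, each at its own precision $p_ir$. In the limit this gives a submodular function $h(p_0,\dots,p_{N-1})$. We want to bound $h(1,0,\dots,0)$ in terms of the values of $h$ on the diagonal, where it is the complexity of the curve. So we move towards the diagonal, closing the gaps $p_i-p_{i+1}$. Submodularity for anisotropic boxes has been used in this way by B\'enard and He \cite{BH}. Passing between neighbouring derivatives recalls the proof of decoupling in \cite{GLYZ}.

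When one gap is strictly the largest, the pair $(\gamma^{(i)},\gamma^{(i+1)})$ looks locally like a line, and there is a dichotomy. Either new digits of $\gamma^{(i+1)}$ cost at most $j$ bits each, or the digits of $\gamma^{(i)}$ carry at least $j+1$ bits each. We prove this with surrogate lines, in the spirit of \cite{CCLLMS,F}. It is an algorithmic form of the broad--narrow argument of Bourgain and Guth \cite{BG}, which Zahl used for lines, combined with Guth's proof \cite{Gu} of the multilinear Kakeya inequality \cite{BCT}.

The difficulty is that the gaps soon become equal, and then the dichotomy does not apply. The main new step, Lemma \ref{lem:ties}, shows that a submodular function cannot have a crease along the set where the gaps tie. Information obtained on one side of a tie therefore passes to the other side. For planes there is only one gap, and Theorem \ref{thm:planes} comes from a finer accounting of the same dichotomy.

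\section{Preliminaries}

We write $K^A(\sigma\mid\tau)$ for prefix-free Kolmogorov complexity relative to an oracle $A$. For $y\in\R^m$, let $[y]_s$ be obtained by rounding each coordinate down to a multiple of $2^{-s}$. Precisions are rounded to integers without comment. Put
\[
K^A_s(y)=K^A([y]_s),\qquad K^A_s(y\mid z)=K^A([y]_s\mid[z]_s).
\]
These agree with the definitions in \cite{LL} up to $O(\log s)$; see \cite{LS}.

For objects of length $O(r)$, the following facts hold with error $O(\log r)$, uniformly in the oracle, which we often omit.
\begin{itemize}
\item $K(\sigma,\sigma'\mid\tau)=K(\sigma\mid\tau)+K(\sigma'\mid\sigma,\tau)$, and extra conditions do not increase complexity.
\item If $\sigma$ lies in a set $S$ that can be enumerated from $\tau$, then $K(\sigma\mid\tau)\le\log|S|$.
\item Every nonempty finite set $S$ contains some $\sigma$ with $K(\sigma\mid\tau)\geq\log|S|$.
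\end{itemize}
We say that $\tau$ \emph{determines} $\sigma$ if $K(\sigma\mid\tau)=O(\log r)$.

Given a family of curves, fix an oracle $A_0$ that lists, for each $s$, a finite $2^{-s}$-dense subset of $W$. It also supplies arbitrarily good approximations to the maps $T_i$, to each listed $w$, and to $\gamma_w^{(i)}$ at dyadic points for $i<N$. An oracle is \emph{admissible} if it is the join of $A_0$ with another oracle. Relative to such an oracle, $[w]_s$ and $[x]_s$ determine $[\gamma_w^{(i)}(x)]_s$. Conversely, given approximations to some derivatives of $\gamma_w$ at a dyadic point, we can search for a listed $w^*$ that fits them up to a bounded multiple of the given accuracies. We call $\gamma_{w^*}$ a \emph{reference curve}.

Finally, let $\dim^A(y)$ and $\Dim^A(y)$ be the lower and upper limits of $K_r^A(y)/r$. The point-to-set principle of J. Lutz and N. Lutz \cite{LL} states that for every $E\subseteq\R^m$,
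\[
\dim_H(E)=\min_A\sup_{y\in E}\dim^A(y),\qquad\dim_P(E)=\min_A\sup_{y\in E}\Dim^A(y).
\]

\section{Bounding the dimension of unions and projections}

We first deduce the classical results from Theorems \ref{thm:curves} and \ref{thm:planes}.

\begin{proof}[Proof of Theorem \ref{thm:unions}]
Fix $\alpha<\dim_H(X)$ and $\ve>0$, and take $\eta\le\ve$ from Theorem \ref{thm:curves}. If $K_\rho(w)\geq\alpha\rho-O(\log r)$ for all $\rho\le r$, then the minimum in that theorem is at least $r\min\{\alpha-m_j,j+1\}-O(\log r)$.

(a) Let $A$ be the join of $A_0$ with an oracle attaining $\dim_H(E)$. Choose $w\in X$ with $\dim^A(w)>\alpha$. Then choose $x$ with $(x,\gamma_w(x))\in E$ and $\dim^{A,w}(x)>1-\eta$. Theorem \ref{thm:curves} applies for all large $r$, and the chain rule gives
\[
\dim_H(E)\geq\dim^A(x,\gamma_w(x))\geq1+\min\{\alpha-m_j,j+1\}-2\ve.
\]

(b) We may assume $\alpha>0$. By Frostman's lemma, a compact subset of $X$ carries a probability measure $\mu$ with $\mu(B(w,t))\lesssim t^\alpha$. Replace $W$ by this subset. Let $A_r$ be the join of $A_0$ with the binary digits of $x$ after the $r$th. These digits are independent of $[x]_r$ under Lebesgue measure. Counting short descriptions shows that
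\[
K_r^{A_r}(x\mid w)\geq r-2\log r,\qquad K^{A_r}_\rho(w)\geq\alpha\rho-3\log r\quad\text{for all }\rho\le r,
\]
outside a set of pairs $(w,x)$ of product measure $O(r^{-2})$. By Borel--Cantelli and Fubini, for almost every $x$ there is a $w$ satisfying both for all large $r$. The oracle $x$ can be simulated from $A_r$ and $[x]_r$, so Theorem \ref{thm:curves} gives
\[
\dim^{A_0,x}(\gamma_w(x))\geq\min\{\alpha-m_j,j+1\}-\ve.
\]
Now suppose that the compact set $\{\gamma_w(x):w\in W\}$ has dimension less than a rational $s$. Using $A_0$ and $x$, we can search for finite covers of it by rational open balls whose radii have arbitrarily small sum of $s$th powers. Hence each of its points has $\dim^{A_0,x}\le s$, as in \cite{Hi}. This proves (b).

For sharpness, let the $l$th coordinate of $\gamma_w$ be any polynomial of degree at most $\#\{i:d_i\geq l\}$ with coefficients in $[-1,1]$. This family has the given ranks, and its first $j$ coordinates involve $j+m_j$ parameters. Leave these free, let the next coordinate be a constant from a set of dimension $\beta\le1$, and let the others vanish. Then $\dim_H(X)=j+m_j+\beta$, each slice has dimension at most $j+\beta$, and the union has dimension at most $1+j+\beta$. For dimensions between $j+1+m_j$ and $j+1+m_{j+1}$, use any set of curves supported in the first $j+1$ coordinates.
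\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proj}]
By analyticity, there is $N\geq2$ such that $(\pi_x,\dots,\pi_x^{(N-1)})$ is injective, and all the ranks are generic, outside a discrete set. At such an $x$, choose $T_i$ injective on the $d_i$-dimensional space $\pi_x^{(i)}\big(\bigcap_{k<i}\ker\pi_x^{(k)}\big)$. Near $x$, replacing $\pi^{(i)}$ by $T_i\pi^{(i)}$ does not change the kernel of $(\pi,\dots,\pi^{(i)})$. So \eqref{eq:order} and \eqref{eq:ranks} hold for $\gamma_w(x)=\pi_xw$ on a small interval, with $w$ in any ball. Apply Theorem \ref{thm:unions}(b) on countably many intervals and balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
By countable stability we may assume that the planes are graphs over the first $k$ coordinates. Fix $\ve>0$, take $\eta\le\ve$ from Theorem \ref{thm:planes} with $M=2$, and let $A$ attain $\dim_P(E)$. Choose $V\in\mathcal V$ with $\Dim^A(V)>\dim_P(\mathcal V)-\ve$. Then choose $(x,V(x))\in E$ with $\dim^{A,V}(x)>k-\eta$. An integer affine change of variables puts $x$ and the coefficients of $V$ in unit cubes, and alters complexities only logarithmically.

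Let $\xi=\beta/(k+1)$. For infinitely many $\rho$ we have $K^A_\rho(V)\geq(k+1)(j+\xi)\rho-\ve\rho$. Use the partition $0\le\rho\le r$ with $r=(1+k\xi)\rho$. If $J$ has mean $t$ on $[0,\rho]$, then $J\geq\lceil t\rceil$ on $[\rho,r]$. So, up to $O(\ve r)$, the expression in braces is at least
\[
t\rho+\lceil t\rceil(r-\rho)+(k+1)\rho\,(j+\xi-t)_+.
\]
If $t>j$, this is at least $(j+\xi)\rho+(j+1)(r-\rho)=jr+\beta\rho$. If $t\le j$, it is at least $tr+(k+1)\rho(j-t)+\beta\rho\geq jr+\beta\rho$, because $r\le(k+1)\rho$. Therefore
\[
\Dim^A(x,V(x))\geq k+j+\frac{\beta}{1+k\xi}-O(\ve),
\]
which is the claim.

For sharpness we may assume $\xi<1$. Take a very rapidly increasing sequence $\rho_i$. Let the first $j$ coordinates of $V$ be arbitrary and the last $d-j-1$ vanish. In the remaining coordinate, allow all $k+1$ coefficients to have nonzero binary digits only in the intervals $((1-\xi)\rho_i,\rho_i]$. This set of planes has packing dimension $(k+1)j+\beta$. Let $(1-\xi)\rho_i\le r\le(1-\xi)\rho_{i+1}$. For $x$ in a bounded set and known to precision $r$, the remaining coordinate of $V(x)$ is described by
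\[
\min\{r-(1-\xi)\rho_i,\ \beta\rho_i\}+o(r)\le\frac{\beta}{1+k\xi}\,r+o(r)
\]
bits. This gives the matching upper bound.
\end{proof}

\section{Proof of Theorem \ref{thm:curves}}

We begin with the lemma on lines that underlies both algorithmic theorems.

\begin{lem}\label{lem:lines}
Fix an integer $0\le j<d$ and $0<\theta<1$. Along a sequence $R\to\infty$, suppose we are given oracles, strings $z$ of length $O(R)$, bounded vectors $a,b\in\R^d$, and $R$-bit numbers $u\in[0,1)$. Put $Y=(u,[a+ub]_R)$ and assume that
\[
K(u\mid[a,b]_R,z)\geq R-o(R),\qquad\liminf\frac{K([b]_{\theta R}\mid Y,z)}{R}>j\theta.
\]
Then $K([a+ub]_R\mid u,z)\geq(j+1)R-O_d(\sqrt\theta R)$ for all large $R$.
\end{lem}

\begin{proof}
All complexities in this proof are conditioned on $z$. Put $\kappa=\theta R$. We may assume that $\theta$ is small in terms of $d$. Identify a bounded pair $(a',b')\in2^{-R}\Z^{2d}$ with the line $t\mapsto(t,a'+tb')$, and let $\ell=[a,b]_R$.

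\medskip\noindent\textbf{Choosing surrogate lines.} Let $S$ be the set of lines $\ell'$ that pass within $C2^{-R}$ of $Y$ and satisfy $K(\ell')\le K(\ell)$, with $C$ so large that $\ell\in S$. This set can be enumerated from $Y$ and $O(\log R)$ bits. Let $\mathcal B$ be the set of dyadic cubes of side $2^{-\kappa}$ that contain the slopes of at least $2^{K(\ell\mid Y)-(d+1)\kappa}$ lines of $S$.

The cube containing $b$ belongs to $\mathcal B$. Otherwise, naming the cube and the position of $\ell$ in it would describe $\ell$ from $Y$ in $K(\ell\mid Y)-\kappa+O(\log R)$ bits. Since $\mathcal B$ can also be enumerated from $Y$ and $O(\log R)$ bits, our second assumption gives $2^{-j\kappa}|\mathcal B|\to\infty$.

In each cube of $\mathcal B$, pick a line $\ell'\in S$ with $K(\ell'\mid Y)\geq K(\ell\mid Y)-O(\kappa)$. By the chain rule, up to $O(\log R)$,
\[
K(Y\mid\ell')=K(Y)+K(\ell'\mid Y)-K(\ell')\geq K(Y\mid\ell)-O(\kappa)\geq R-O(\kappa).
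\]
The $2^{-\kappa}$-neighbourhood of an affine subspace of dimension at most $j$ meets only $O(2^{j\kappa})$ of the cubes. So among the picked lines we can choose $\ell_0,\dots,\ell_{j+1}$ such that each slope $b_i$ is at distance at least $2^{-\kappa}$ from the affine span of the earlier ones.

\medskip\noindent\textbf{Counting digits in blocks.} Let $\lambda=R/\lceil\theta^{-1/2}\rceil$ and $v_i=(1,[b_i]_\lambda)$. As $\lambda$ is much larger than $\kappa$, we have $|v_0\wedge\dots\wedge v_{j+1}|\geq2^{-O(\kappa)}$. Add standard basis vectors to get a basis $\mathcal A$ of $\R^{d+1}$ with determinant at least $2^{-O(\kappa)}$ in absolute value. It has a description of length $O(\lambda)$.

Fix $s\in\{0,\lambda,\dots,R-\lambda\}$. Let $\xi=(\xi_0,\dots,\xi_d)$ be the coordinates of $2^s(Y-[Y]_s)$ in the basis $\mathcal A$, rounded to precision $\lambda$. Given $[Y]_s$ and $\mathcal A$, each of $\xi$ and $[Y]_{s+\lambda}$ can be computed from the other with $O(\kappa)$ bits. Also, $Y$ differs from the point of $\ell_i$ above $[u]_s$ by a multiple of $v_i$ plus $O(2^{-s-\lambda})$. So if $\ell_i$ is given as well, then $(\xi_m)_{m\ne i}$ costs only $O(\kappa)$ bits. Hence
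\begin{align*}
K([Y]_{s+\lambda}\mid[Y]_s,\mathcal A)
&\geq\sum_{i=0}^{j+1}K\big(\xi_i\mid(\xi_m)_{m\neq i},[Y]_s,\mathcal A\big)-O(\kappa)\\
&\geq\sum_{i=0}^{j+1}K([Y]_{s+\lambda}\mid[Y]_s,\ell_i,\mathcal A)-O(\kappa).
\end{align*}
Summing over $s$ gives
\[
K(Y)\geq\sum_{i=0}^{j+1}K(Y\mid\ell_i)-O(\lambda+\kappa R/\lambda)\geq(j+2)R-O(\sqrt\theta R).
\]
Subtracting the $R$ bits of $u$ finishes the proof.
\end{proof}

\subsection{The limiting profile}

Suppose that Theorem \ref{thm:curves} fails for some $\ve$. Then its conclusion fails along a sequence of quadruples $(A,w,x,r)$ with $r\to\infty$ and $K_r^A(x\mid w)\geq r-o(r)$. Write $\gamma=\gamma_w$ and replace $x$ by $[x]_r$. For $p=(p_0,\dots,p_{N-1})\in[0,1]^N$, put
\[
Q(p)=\big([\gamma^{(i)}(x)]_{p_ir}\big)_{i<N}.
\]
Changing one $p_i$ by $t$ changes $K(Q(p)\mid x)$ by at most $dtr+O(\log r)$. So along a subsequence, $K(Q(p)\mid x)/r$ converges uniformly to a nondecreasing Lipschitz function $h(p)$. Let $e_0,\dots,e_{N-1}$ be the standard basis. The function $h$ has three elementary properties.

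\begin{enumerate}
\item[(H1)] $h(p+te_i)-h(p)$ is nonincreasing in $p_k$ for $k\ne i$ and $t>0$.
\item[(H2)] $h(1,0,\dots,0)=\lim K_r(\gamma(x)\mid x)/r$ and $h(\rho,\dots,\rho)=\lim K_{\rho r}(w)/r$.
\item[(H3)] If $l\geq1$ and $p_l+t\le p_k$ for all $k<l$, then $h(p+te_l)-h(p)\le d_lt$.
\end{enumerate}

Indeed, (H1) says that extra conditions do not increase complexity. For (H2), given $x$, each of $Q(\rho,\dots,\rho)$ and $[w]_{\rho r}$ determines the other by \eqref{eq:order}, and $x$ shares only $o(r)$ bits with $[w]_r$. For (H3), spend $d_ltr$ bits on further digits of $T_l\gamma^{(l)}(x)$, choose a reference curve, and apply \eqref{eq:ranks}.

By (H2), we reach a contradiction once we find $\rho\in[0,1]$ with
\begin{equation}\label{eq:goal}
h(1,0,\dots,0)\geq h(\rho,\dots,\rho)-m_j\rho+(j+1)(1-\rho).
\end{equation}
Define the \emph{gaps} of $p$ by $g_i=p_i-p_{i+1}$ for $i\le N-2$, and $g_{N-1}=0$.

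\begin{lem}\label{lem:gap}
Suppose all gaps of $p$ are nonnegative. Let $i\le N-2$ and $y>0$ satisfy $g_i\geq g_k+4y$ for all $k\ne i$. If $h(p+\kappa e_{i+1})-h(p)>j\kappa$ for some $0<\kappa\le y$, then
\[
h(p)-h(p-ye_i)\geq(j+1)y.
\]
\end{lem}

\begin{proof}
Cut $[p_{i+1},p_{i+1}+\kappa]$ into many equal pieces. On one of them the increment of $h$ still exceeds $j$ times the length. Move $p_{i+1}$ to the left endpoint of this piece. By (H1) this can only decrease $h(p)-h(p-ye_i)$, and afterwards $g_i\geq g_k+2y$ for $k\ne i$. So we may assume this weaker condition, with $\theta=\kappa/y$ arbitrarily small, and it suffices to prove the conclusion with error $O(\sqrt\theta y)$.

Let $p'=p-ye_i$, $\tau=g_i-y$ and $R=yr$. All gaps of $p'$ are at most $\tau$, and $g_{i+1}\le\tau-y$. Write
\[
x=x_0+2^{-\tau r}u+x_1,
\]
where $x_0=[x]_{\tau r}$, the number $u$ consists of the next $R$ digits, and $x_1$ is the rest. Let $z$ consist of $x_0$, $x_1$ and $([\gamma^{(k)}(x_0)]_{p'_kr})_{k<N}$. Compute a reference curve $\gamma^*$ from $z$ and put $\Delta=\gamma-\gamma^*$.

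Set $p'_N=p'_{N-1}$. We have $|\Delta^{(k)}(x_0)|\lesssim2^{-p_k'r}$ for $k<N$, and \eqref{eq:order} gives $\|\Delta^{(N)}\|_\infty\lesssim2^{-p'_Nr}$. Since no gap exceeds $\tau$, Taylor's theorem yields
\begin{equation}\label{eq:stable}
|\Delta^{(k)}(t)|\lesssim2^{-p'_kr}\qquad\text{for }|t-x_0|\le2^{-\tau r},\ 0\le k\le N.
\end{equation}
Thus $(z,u)$ determines $(Q(p'),x)$. The converse holds by the same argument with $x$ and $x_0$ exchanged.

Put $a=2^{p_i'r}\Delta^{(i)}(x_0)$ and $b=2^{p_{i+1}r}\Delta^{(i+1)}(x_0)$. These are bounded. Use Taylor's theorem again, with \eqref{eq:stable} for $k=i+2$. Since $p_i'=p_{i+1}+\tau$ and $g_{i+1}-\tau\le-y$,
\[
2^{p_i'r}\Delta^{(i)}(x)=a+ub+O(2^{-R}),\qquad2^{p_{i+1}r}\Delta^{(i+1)}(x)=b+O(2^{-R}).
\]
Consequently, up to $o(r)$,
\begin{align*}
r\big(h(p)-h(p')\big)&=K([a+ub]_R\mid u,z),\\
r\big(h(p+\kappa e_{i+1})-h(p)\big)&=K([b]_{\theta R}\mid[a+ub]_R,u,z).
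\end{align*}
Finally, $[a,b]_R$ and $z$ are determined by $[w]_r$ and the $r-R$ bits of $x_0$ and $x_1$. As $K_r(x\mid w)\geq r-o(r)$, it follows that $K(u\mid[a,b]_R,z)\geq R-o(r)$. Now apply Lemma \ref{lem:lines}.
\end{proof}

\subsection{Crossing the ties}

Let $\mathcal D$ be the compact set of $p\in[0,1]^N$ with $g_0\geq g_1\geq\dots\geq g_{N-1}=0$.

\begin{lem}\label{lem:ties}
Let $p\in\mathcal D$ satisfy $g_0=\dots=g_{l-1}=\tau>g_l$, where $1\le l\le N-1$. Put
\[
P(q,\sigma)=(q+l\sigma,\ \dots,\ q+\sigma,\ q,\ p_{l+1},\dots,p_{N-1}),
\]
so that $p=P(p_l,\tau)$. If $h(p+\kappa e_l)-h(p)>j\kappa$ for all small $\kappa>0$, then for $g_l<\sigma_0<\tau$,
\[
h(p)-h(P(p_l,\sigma_0))\geq(j+1)\binom{l+1}{2}(\tau-\sigma_0).
\]
\end{lem}

\begin{proof}
Fix a small $\kappa$ with $g_l+\kappa<\sigma_0<\tau-\kappa$. The function $\phi(q)=h(p+(q-p_l)e_l)$ is Lipschitz, so $\phi'>j$ on some compact set $Z\subseteq(p_l,p_l+\kappa)$ of positive measure. Let $\Omega$ be the product of the convex hull of $Z$ with $[\sigma_0,\tau-\kappa]$. For $(q,\sigma)\in\Omega$, the first $l$ coordinates of $P=P(q,\sigma)$ are smaller than those of $p$, and the first $l+1$ stay in a compact subset of $(0,1)$.

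Let $\delta>0$ be small. For distinct $i,k\le l$ and a point $\zeta$, define
\[
\nabla_i(\zeta)=h(\zeta)-h(\zeta-\delta e_i),\qquad I_{ik}(\zeta)=\nabla_i(\zeta-\delta e_k)-\nabla_i(\zeta).
\]
Then $I_{ik}=I_{ki}$, and $I_{ik}\geq0$ by (H1). Below, $v$ denotes an integer vector supported on the coordinates $0,\dots,l$.

\medskip\noindent\textbf{The mixed differences are negligible.} We claim that for $i<k\le l$ and each fixed $v$,
\begin{equation}\label{eq:mixed}
\iint_\Omega I_{ik}(P+\delta v)\,dq\,d\sigma=O(\delta^2).
\end{equation}
We use induction on $i$. Put $\omega=\sum_{m\le l}(m-i)e_m$. Its $i$th coordinate vanishes, and
\[
P(q,\sigma)+\delta\omega=P(q+(l-i)\delta,\ \sigma-\delta).
\]
Since $\nabla_i=O(\delta)$, and this shift changes $\Omega$ by area $O(\delta)$,
\[
\iint_\Omega\Big(\nabla_i\big(P+\delta(v-e_k)\big)-\nabla_i\big(P+\delta(v-e_k+\omega)\big)\Big)\,dq\,d\sigma=O(\delta^2).
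\]
Expand the integrand along a shortest lattice path from $v-e_k$ to $v-e_k+\omega$ whose first step is $e_k$. That step contributes $I_{ik}(P+\delta v)$. Every other step $+e_m$ has $m>i$ and contributes a nonnegative term. Every step $-e_m$ has $m<i$ and contributes minus a translate of $I_{mi}$, whose integral is $O(\delta^2)$ by induction. There are no such steps when $i=0$. This proves \eqref{eq:mixed}.

Let $B=(N+4)^2$, and let $\mathcal E=\mathcal E(q,\sigma)$ be the sum of $I_{ik}(P+\delta v)$ over all $i<k\le l$ and $|v|_\infty\le B$. Then $\iint_\Omega\mathcal E=O(\delta^2)$. Following a lattice path once more,
\begin{equation}\label{eq:transfer}
|\nabla_i(P+\delta v)-\nabla_i(P+\delta v')|\le\mathcal E\qquad\text{if }v_i=v'_i\text{ and }|v|_\infty,|v'|_\infty\le B.
\end{equation}

\medskip\noindent\textbf{Passing down the derivatives.} Suppose that $q\in Z$ and $\mathcal E\le\delta/2$. For integers $0\le i,t<l$, define $v=v(i,t)$ as follows. Let $v_i=-t$. Let $v_{i+1}=0$ if $i=l-1$, and $v_{i+1}=-1$ otherwise. Choose the remaining entries so that $v_k-v_{k+1}=-(l+4)$ for all $k<l$ with $k\neq i$.

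At $P+\delta v$, the $i$th gap is at least $\sigma-l\delta$. For small $\delta$, all the other gaps lie in $[0,\sigma-(l+4)\delta]$. So the gap condition of Lemma \ref{lem:gap} holds there with $y=\delta$. We show by downward induction on $i$ that
\begin{equation}\label{eq:full}
\nabla_i\big(P+\delta v(i,t)\big)\geq(j+1)\delta.
\end{equation}
If $i=l-1$, then $P+\delta v$ has $l$th coordinate $q$, and its other coordinates are at most those of $p$. By (H1) and $\phi'(q)>j$, the remaining hypothesis of Lemma \ref{lem:gap} holds. If $i<l-1$, then \eqref{eq:transfer} and the inductive hypothesis give
\begin{align*}
h(P+\delta v+\delta e_{i+1})-h(P+\delta v)&=\nabla_{i+1}\big(P+\delta(v+e_{i+1})\big)\\
&\geq\nabla_{i+1}\big(P+\delta v(i+1,0)\big)-\delta/2>j\delta.
\end{align*}
In both cases Lemma \ref{lem:gap} gives \eqref{eq:full}.

\medskip\noindent\textbf{Integrating.} We go from $P(q,\sigma)$ to $P(q,\sigma-\delta)$ by lowering the $i$th coordinate $l-i$ times, for each $i<l$. This takes $\binom{l+1}2$ steps. By \eqref{eq:transfer} and \eqref{eq:full}, for $q\in Z$,
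\[
h(P(q,\sigma))-h(P(q,\sigma-\delta))\geq(j+1)\binom{l+1}{2}(\delta-2\mathcal E).
\]
This remains true when $\mathcal E>\delta/2$, since the right side is then negative. Integrate over $Z\times[\sigma_0,\tau-\kappa]$, divide by $\delta|Z|$, and let $\delta\to0$. We obtain
\[
\frac1{|Z|}\int_Z\big(h(P(q,\tau-\kappa))-h(P(q,\sigma_0))\big)\,dq\geq(j+1)\binom{l+1}2(\tau-\kappa-\sigma_0).
\]
Letting $\kappa\to0$ proves the lemma.
\end{proof}

\subsection{Reaching the diagonal}

Put $c_0=j+1$ and $c_i=\min\{j,d_i\}$ for $i\geq1$, and define
\[
\Psi(p)=h(p)-\sum_{i<N}c_ip_i.
\]
Among the minimizers of $\Psi$ on $\mathcal D$, choose $p$ with $\sum g_i^2$ as small as possible. We claim that all its gaps vanish.

If not, let $\tau=g_0>0$ and let $l$ be the first index with $g_l<\tau$. For small $\kappa>0$, the point $p+\kappa e_l$ lies in $\mathcal D$ and has smaller $\sum g_i^2$. It is therefore not a minimizer, so
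\[
h(p+\kappa e_l)-h(p)>c_l\kappa.
\]
By (H3) this forces $c_l<d_l$, and hence $c_l=j$. Lemma \ref{lem:ties} now applies. Since every $c_i$ is at most $j+1$, it gives $\Psi(P(p_l,\sigma_0))\le\Psi(p)$ for $g_l<\sigma_0<\tau$. But $P(p_l,\sigma_0)$ lies in $\mathcal D$ and has smaller $\sum g_i^2$, a contradiction.

Thus $p=(\rho,\dots,\rho)$ for some $\rho$. Since $(1,0,\dots,0)\in\mathcal D$, we have $\Psi(1,0,\dots,0)\geq\Psi(p)$, which is \eqref{eq:goal}. This completes the proof of Theorem \ref{thm:curves}. \qed

\section{Proof of Theorem \ref{thm:planes}}

Suppose the theorem fails. As before, take a sequence of counterexamples with $r\to\infty$ and $K_r(x\mid V)\geq kr-o(r)$, and replace $x$ by $[x]_r$. Write $b=(b_1,\dots,b_k)$. Along a subsequence, the ratios $\rho_i/r$ converge and
\[
H(s,\rho)=\lim\frac1rK\big([V(x)]_{sr},[b]_{\rho r}\mid x\big)
\]
exists uniformly on $[0,1]^2$. The function $H$ is nondecreasing and Lipschitz, and it satisfies (H1). Moreover $f(\rho):=H(\rho,\rho)=\lim K_{\rho r}(V)/r$, and we must bound $H(1,0)$ from below.

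\medskip\noindent\textbf{Two inequalities.} Let $0\le j<d$ and $\rho<\rho'\le s_1<s_2\le s$. We claim that
\begin{equation}\label{eq:R1}
H(s,\rho')-H(s,\rho)>kj(\rho'-\rho)\quad\Longrightarrow\quad H(s_2,\rho)-H(s_1,\rho)\geq(j+1)(s_2-s_1).
\end{equation}
By (H1) we may take $s=s_2$. Choose an arbitrarily short interval $[q,q+\kappa]\subseteq[\rho,\rho']$ on which $H(s,\cdot)$ increases by more than $kj\kappa$. Along a further subsequence, one vector $b_i$ satisfies
\[
\lim\frac1rK\big([b_i]_{(q+\kappa)r}\mid[V(x)]_{sr},[b]_{qr},x\big)>j\kappa.
\]
Let $R=(s_2-s_1)r$. Let $u$ consist of the $R$ digits of $x_i$ following position $(s_1-q)r$, and let $x^0$ be $x$ with those digits set to zero. Put $z=(x^0,[V(x^0)]_{s_1r},[b]_{qr})$ and
\[
a'=2^{s_1r}\big(V(x^0)-[V(x^0)]_{s_1r}\big),\qquad b'=2^{qr}\big(b_i-[b_i]_{qr}\big).
\]
Then $2^{s_1r}V(x)$ equals $a'+ub'$ plus a vector computable from $(z,u)$. Each of $(z,u)$ and $([V(x)]_{s_1r},[b]_{qr},x)$ determines the other, and $K(u\mid[a',b']_R,z)\geq R-o(r)$. Lemma \ref{lem:lines} therefore gives
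\[
H(s_2,q)-H(s_1,q)\geq(j+1)(s_2-s_1)-O(\sqrt\kappa).
\]
Use (H1) to replace $q$ by $\rho$, and let $\kappa\to0$. This proves \eqref{eq:R1}.

At points of differentiability with $\rho<s$, \eqref{eq:R1} gives $\partial_sH\geq\lceil\partial_\rho H/k\rceil$, so $k\,\partial_sH\geq\partial_\rho H$. Integrating along almost every line and using continuity, we get
\begin{equation}\label{eq:R2}
H(s+\delta,\rho-\delta/k)\geq H(s,\rho)\qquad\text{for }\delta/k\le\rho\le s\le1-\delta.
\end{equation}

\medskip\noindent\textbf{Loads.} Let $1/\delta$ be a large integer. Cut $[0,1]$ into \emph{steps} of length $\delta$, and cut each step into $k$ \emph{pieces} of length $\delta/k$. For a piece $I=[\rho,\rho']$ and $s\geq\rho'$, define its \emph{load} by
\[
c_s(I)=H(s,\rho')-H(s,\rho)\in[0,d\delta].
\]
Loads are nonincreasing in $s$ by (H1), and
\begin{equation}\label{eq:total}
H(1,0)=f(1)-\sum_Ic_1(I).
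\end{equation}
On the step $[s,s+\delta)$, let $J$ be the maximum of $\lceil c_1(I)/\delta\rceil$ over the pieces $I\subseteq[0,s]$, with $J=0$ on the first step. Then $J$ is nondecreasing with values in $\{0,\dots,d\}$.

Consider a maximal run of steps $[s_0,s_1)$ on which $J$ is constant. Every piece in it, outside its last step, has $c_1(I)\le J\delta$. We claim that
\begin{equation}\label{eq:run}
\sum_{I\subseteq[s_0,s_1]}c_1(I)\le\sum_{s}\Big(\min\{f(s+\delta)-f(s),\ (k+1)J\delta\}-J\delta\Big)+O(\delta),
\end{equation}
where $[s,s+\delta)$ ranges over the steps of the run.

This is clear if $J=0$. Otherwise, some piece in $[s_0-\delta,s_0]$ has $c_1(I)>(J-1)\delta$. Let $\rho_*$ be its left endpoint, and define
\[
F(s)=\sum_{I\subseteq[\rho_*,s]}\min\{c_s(I),J\delta\}.
\]
We have $F(s_0)=O(\delta)$, and the left side of \eqref{eq:run} is at most $F(s_1)+O(\delta)$. So it suffices to bound the increments of $F$. Old terms do not grow and each step brings $k$ new ones, so $F(s+\delta)-F(s)\le kJ\delta$. It remains to show that
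\begin{equation}\label{eq:step}
F(s+\delta)-F(s)\le f(s+\delta)-f(s)-J\delta.
\end{equation}

If no piece in $[\rho_*,s]$ has $c_s(I)>J\delta$, then
\[
F(s)=f(s)-H(s,\rho_*),\qquad F(s+\delta)\le f(s+\delta)-H(s+\delta,\rho_*).
\]
Now \eqref{eq:step} follows from \eqref{eq:R1} with $j=J-1$, applied to the piece that begins at $\rho_*$.

Otherwise let $[\rho-\delta/k,\rho]$ be the last such piece. This piece and the later ones contribute exactly $J\delta+f(s)-H(s,\rho)$ to $F(s)$. They contribute at most $f(s+\delta)-H(s+\delta,\rho-\delta/k)$ to $F(s+\delta)$. The earlier terms do not grow, so \eqref{eq:step} follows from \eqref{eq:R2}. This proves \eqref{eq:run}.

\medskip\noindent\textbf{Conclusion.} There are at most $d+1$ runs. Summing \eqref{eq:run} and using \eqref{eq:total},
\[
H(1,0)\geq\int_0^1J+\sum_s\big(f(s+\delta)-f(s)-(k+1)J\delta\big)_+-O(\delta),
\]
where the sum is now over all steps. Group the steps according to the limiting partition, at a cost of $O(M\delta)$. A sum of positive parts is at least the positive part of the sum. For small $\delta$ this contradicts the choice of our sequence, and Theorem \ref{thm:planes} follows. \qed

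\medskip

Finally, we explain why the bound is optimal. Let $f$ be piecewise linear with $f(0)=0$ and slopes in $[0,(k+1)d]$. For $0\le j<d$, define $f_j$ by $f_j(0)=0$ and
\[
f_j'=\min\{k+1,\ (f'-(k+1)j)_+\}.
\]
Number the coordinates of $V$ from $0$. Choose the coefficients of the $j$th coordinate to have independent random digits with density $f_j'/(k+1)$, rescaled to $[0,r]$, and zeros elsewhere. With high probability, $K_{\rho r}(V)=rf(\rho)+o(r)$ for all $\rho\le1$.

Given a nondecreasing $J:[0,1]\to\{0,\dots,d\}$, let $t_j$ be the length of the interval on which $J\le j$. Describe the $j$th coordinate of $V(x)$ by its coefficients at precision $t_jr$ and $(1-t_j)r$ further bits. This gives
\[
\frac{K_r(V(x)\mid x)}r\le\sum_{j<d}\big(f_j(t_j)+1-t_j\big)+o(1)=\int_0^1J+\int_0^1\big(f'-(k+1)J\big)_++o(1),
\]
which matches Theorem \ref{thm:planes} as the partition is refined.

\begin{thebibliography}{99}

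\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem{BCT} J. Bennett, A. Carbery, and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006).

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{CCLLMS} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo, and D. M. Stull, \emph{Algorithmic information bounds for distances and orthogonal projections}, preprint, 2025.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{FH} K. J. Falconer and J. D. Howroyd, \emph{Projection theorems for box and packing dimensions}, Math. Proc. Cambridge Philos. Soc. \textbf{119} (1996).

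\bibitem{F} J. B. Fiedler, \emph{The information content of points on lines and $k$-plane extensions}, preprint, 2025.

\bibitem{F2} J. B. Fiedler, \emph{On the packing dimension of unions and extensions of $k$-planes}, J. Geom. Anal. \textbf{36} (2026).

\bibitem{G} S. Gan, \emph{Hausdorff dimension of unions of $k$-planes}, preprint, 2023.

\bibitem{GGW} S. Gan, S. Guo, and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. \textbf{12} (2024).

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021).

\bibitem{Gu} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015).

\bibitem{H} K. H\'era, \emph{Hausdorff dimension of Furstenberg-type sets associated to families of affine subspaces}, Ann. Acad. Sci. Fenn. Math. \textbf{44} (2019).

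\bibitem{HKM} K. H\'era, T. Keleti, and A. M\'ath\'e, \emph{Hausdorff dimension of unions of affine subspaces and of Furstenberg-type sets}, J. Fractal Geom. \textbf{6} (2019).

\bibitem{Hi} J. M. Hitchcock, \emph{Correspondence principles for effective dimensions}, Theory Comput. Syst. \textbf{38} (2005).

\bibitem{KOV} A. K\"aenm\"aki, T. Orponen, and L. Venieri, \emph{A Marstrand-type restricted projection theorem in $\R^3$}, Amer. J. Math. \textbf{147} (2025).

\bibitem{LL} J. H. Lutz and N. Lutz, \emph{Algorithmic information, plane Kakeya sets, and conditional dimension}, ACM Trans. Comput. Theory \textbf{10} (2018).

\bibitem{LS} N. Lutz and D. M. Stull, \emph{Bounding the dimension of points on a line}, Inform. and Comput. \textbf{275} (2020).

\bibitem{O} D. M. Oberlin, \emph{Exceptional sets of projections, unions of $k$-planes and associated transforms}, Israel J. Math. \textbf{202} (2014).

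\bibitem{PYZ} M. Pramanik, T. Yang, and J. Zahl, \emph{A Furstenberg-type problem for circles, and a Kaufman-type restricted projection theorem in $\R^3$}, preprint, 2022.

\bibitem{W} T. Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. \textbf{119} (1997).

\bibitem{Z1} J. Zahl, \emph{Unions of lines in $\R^n$}, Mathematika \textbf{69} (2023).

\bibitem{Z2} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, Duke Math. J. \textbf{175} (2026).

\end{thebibliography}

\end{document}
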